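# Intermediate Jacobian torsors obstruct stable rationality: real intersections of two quadrics in $\mathbf P^5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that torsors under the intermediate Jacobian of a threefold can obstruct stable rationality, not only rationality. We obtain smooth intersections of two quadrics in $\mathbf P^5_{\mathbf R}$ with nonempty connected real locus that are not stably rational. This answers a question of Colliot-Thélène, Pirutka and Scavia. We then determine exactly which smooth real intersections of two quadrics in $\mathbf P^5$ are retract rational.

## 1. Introduction

All fields have characteristic zero. A smooth projective $k$-variety $X$ is *$\mathrm{CH}_0$-trivial* if $\deg:\mathrm{CH}_0(X_E)\to\mathbf Z$ is bijective for every field $E\supset k$. It is *retract rational* if the identity of a dense open subset factors through an open subset of an affine space. One has
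$$\text{rational}\Rightarrow\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow \mathrm{CH}_0\text{-trivial}.$$
Over $\mathbf R$, the last property forces $X(\mathbf R)$ to be nonempty and connected; see [CP, §1.1].

### What was known

A smooth intersection of two quadrics $X\subset\mathbf P^5_k$ is rational if and only if it contains a line over $k$. This is due to Hassett–Tschinkel [HT1] over $\mathbf R$ and to Benoist–Wittenberg [BW1] in general. Similar criteria hold for Fano threefolds of degree 18 [HT2] and in other degrees [KP]. The proofs use torsors under the intermediate Jacobian and give no information on stable rationality.

Tschinkel and Zhang [TZ] found stably rational, nonrational $X$ over $\mathbf Q$ and $\mathbf C(t)$. In the other direction, Colliot-Thélène, Pirutka and Scavia [CPS] used degeneration to construct stably irrational $X$ with semi-algebraically connected real locus over the field of real Puiseux series. They left open whether such examples exist over $\mathbf R$.

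Colliot-Thélène and Pirutka [CP] asked two related questions.

- Is there a real quadric surface bundle over $\mathbf P^1$, with integral geometric fibres and connected real locus, that is not $\mathrm{CH}_0$-trivial?
- Are the threefolds $x^2+y^2+z^2=u\,p(u)$, with $p$ positive, always $\mathrm{CH}_0$-trivial?

They answered the second for several classes of $p$. Over real Puiseux series its answer is negative [BP].

### New results

**Theorem 1.** *Let $a_1,\dots,a_5$ be the roots of $t^5-5t^3+4t-1$, which are all real. The smooth threefold*
$$x_1^2+\dots+x_5^2=x_0^2,\qquad a_1x_1^2+\dots+a_5x_5^2=0$$
*in $\mathbf P^5_{\mathbf R}$ has real locus $S^1\times S^2$. It is not $\mathrm{CH}_0$-trivial, and so not stably rational over $\mathbf R$.*

This answers the question of [CPS] for intersections of two quadrics in $\mathbf P^5$. Through the quadric surface bundle of §3.1, it also answers the first question of [CP].

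In general, let $F$ be the surface of lines on $X$. It is a torsor under the principally polarized intermediate Jacobian $(J,\theta)$.

**Theorem 2.** *Let $X\subset\mathbf P^5_{\mathbf R}$ be a smooth intersection of two quadrics containing no real line. The following are equivalent:*

*(a) $X$ is retract rational.*

*(b) $X$ is $\mathrm{CH}_0$-trivial.*

*(c) $X(\mathbf R)$ is nonempty and connected, and $F$ contains a curve $C$ defined over $\mathbf R$ with $(C\cdot\theta)$ odd.*

*Consider the open set of pairs of real quadratic forms for which $X$ is smooth, has no real line, and has nonempty connected real locus. These conditions hold on a dense subset of it of measure zero.*

Theorem 2 rests on two results valid over any field of characteristic zero. For the first, let $X$ be a smooth projective geometrically rational threefold with $\mathrm{Pic}(X_{\bar k})\cong\mathbf Z$, and let $(J,\theta)$ be its intermediate Jacobian, of dimension $g\ge1$. Let $P\in H^1(k,J)$ be the class of the torsor of one-cycles of minimal positive degree. Let $\Theta\in H^1(k,J)$ be the class of the torsor of theta divisors on $J$.

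**Theorem 3.** *Assume that $\mathrm{NS}(J_{\bar k})^{\mathrm{Gal}(\bar k/k)}=\mathbf Z\theta$. This holds, for example, if $\mathrm{End}_k(J)=\mathbf Z$.*

*(a) If $X$ is $\mathrm{CH}_0$-trivial, then $\Theta=(g-1)P$.*

*(b) If $X$ is an intersection of two quadrics in $\mathbf P^5$, then $X$ is $\mathrm{CH}_0$-trivial if and only if it is rational, that is, contains a line.*

*(c) If $X$ is a Fano threefold of index one and degree 18, then $X$ is stably rational if and only if it is rational.*

The hypothesis cannot be dropped in (b), by [TZ] or by Theorem 2.

**Theorem 4.** *Let $X\subset\mathbf P^5_k$ be any smooth intersection of two quadrics. Two points of $X(k)$ are $R$-equivalent if and only if they are rationally equivalent. Moreover, $X$ is retract rational if and only if it is $\mathrm{CH}_0$-trivial.*

The proof of Theorem 2 also answers the second question of [CP].

**Theorem 5.** *Let $p\in\mathbf R[u]$ be monic, nonconstant, separable and positive on $\mathbf R$. The smooth projective models of $x^2+y^2+z^2=u\,p(u)$ are $\mathrm{CH}_0$-trivial.*

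We do not decide whether the threefolds satisfying Theorem 2(c) are stably rational.

### Method

The idea we take from [HT2, §5] is that curves of degree $d$ map to a torsor of class $dP$, and that rationality forces relations between these torsors and the Picard torsors of a curve. We show that a decomposition of the diagonal already forces such relations. To do this, we carry out Voisin's construction of the minimal class [V] over $k$ and record which torsor each of her curves lies in.

## 2. The obstruction

Let $X$ be as in the paragraph before Theorem 3. By [BW1, Theorem 3.1], $\mathrm{CH}^2(X_{\bar k})$ is the group of $\bar k$-points of a smooth $k$-group scheme with identity component $J$. In our situation its component group is $\mathbf Z$. Write $T^d$ for the components, so that $P=[T^1]$ and $[T^d]=dP$.

Let $\mathcal T_d$ be the set of effective divisors of class $\theta$ on $T^d_{\bar k}$. Translation makes it a $J$-torsor, and $\Theta=[\mathcal T_0]$. The translation map $T^d\times\mathcal T_0\to\mathcal T_d$ and the action of $-1$ on $\mathcal T_0$ give
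$$[\mathcal T_d]=\Theta+dP,\qquad 2\Theta=0. \tag{1}$$

A class $\Gamma\in\mathrm{CH}^2(C\times X)$, with $C$ a smooth projective $k$-curve, induces Galois-equivariant maps
$$\Gamma^*:\mathrm{CH}^2(X_{\bar k})\to\mathrm{Pic}(C_{\bar k}),\qquad \Gamma_*:\mathrm{Pic}(C_{\bar k})\to\mathrm{CH}^2(X_{\bar k}).$$
In this section, connected curves need not be geometrically connected.

**Lemma 2.1.** *If $X$ is $\mathrm{CH}_0$-trivial, there are smooth projective connected $k$-curves $C_i$ and classes $\Gamma_i\in\mathrm{CH}^2(C_i\times X)$ such that*
$$\mathrm{id}=\sum_i\pm\,\Gamma_{i*}\Gamma_i^*\quad\text{on }\mathrm{CH}^2(X_{\bar k}).$$

*Proof.* The diagonal is rationally equivalent over $k$ to $X\times z$ plus a cycle supported on $D\times X$, where $z$ is a zero-cycle and $D$ is a divisor. Choose a birational morphism $\pi:X'\to X$, with $X'$ smooth and projective, such that $\pi^{-1}(D)$ has strict normal crossings. Let $j_l:D_l\to X'$ be its components.

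By localization, the graph of $\pi$ has class
$$X'\times z+\sum_l(j_l\times\mathrm{id})_*Z_l,\qquad Z_l\in\mathrm{CH}^2(D_l\times X).$$
The term $X'\times z$ acts as zero on one-cycles in both directions. Therefore, on $\mathrm{CH}^2(X_{\bar k})$,
$$\mathrm{id}=\pi_*\pi^*=\sum_{l,l'}Z_{l'*}\,j_{l'}^*\,j_{l*}\,Z_l^*.$$

For $l=l'$, the map $j_l^*j_{l*}$ is multiplication by the first Chern class of the normal bundle. By Bertini, that class is $B-B'$ for smooth $k$-curves $B,B'\subset D_l$. The corresponding term is $\Gamma_*\Gamma^*-\Gamma'_*\Gamma'^*$, where $\Gamma=Z_l|_B$ and $\Gamma'=Z_l|_{B'}$.

For $l\ne l'$, let $\Gamma,\Gamma'$ be the restrictions of $Z_l,Z_{l'}$ to the smooth curve $D_l\cap D_{l'}$. The terms $(l,l')$ and $(l',l)$ add up to
$$\Gamma'_*\Gamma^*+\Gamma_*\Gamma'^*=(\Gamma+\Gamma')_*(\Gamma+\Gamma')^*-\Gamma_*\Gamma^*-\Gamma'_*\Gamma'^*.$$
Splitting each curve into connected components finishes the proof. ∎

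Fix one pair $(C,\Gamma)$. The Galois group permutes the components of $C_{\bar k}$ transitively. Hence $c\mapsto\Gamma_*(c)$ is a $k$-morphism $f:C\to T^d$ for a single integer $d$. Put
$$\tau=\deg f^*\theta,\qquad m=\deg\Gamma^*\gamma\quad(\gamma\in T^1(\bar k)),$$
where degrees are summed over all geometric components.

For $W\in\mathcal T_d$ and $x\in J(\bar k)$, let $W_x$ be the translate $W+x$. Define
$$a(x)=\Gamma_*f^*\mathcal O(W_x-W).$$
This does not depend on $W$, so $a\in\mathrm{End}_k(J)$. It is the Matsusaka–Morikawa endomorphism of the cycle $f_*C$ and the class $\theta$. The sign is chosen so that an Abel–Jacobi curve in its Jacobian gives the identity.

We use two standard facts about it [BL, §§5.4, 11.6]. Its trace on the Tate module is $2\tau$. Up to sign, it is the composite of $\Gamma_*:\mathrm{Pic}^0_C\to J$ with its adjoint for the principal polarizations, so it is Rosati-symmetric.

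The polarizations are given up to sign by cup product, for which $\Gamma_*$ and $\Gamma^*$ are adjoint up to sign. Thus $\Gamma_*\Gamma^*=\pm a$ on $J$.

**Lemma 2.2.** *In $H^1(k,J)$ one has*
$$\pm\,aP=md\,P, \tag{2}$$
$$a(\Theta+dP)=\tau d\,P. \tag{3}$$

*Proof.* If a Galois-equivariant map of torsors $\sigma:T\to T'$ satisfies $\sigma(t+x)=\sigma(t)+b(x)$, then $[T']=b[T]$.

For (2), apply this to $\Gamma_*\Gamma^*:T^1\to T^{md}$. For (3), apply it to
$$\mathcal T_d\to T^{\tau d},\qquad W\mapsto\Gamma_*f^*\mathcal O(W),$$
and use (1). ∎

When $X$ is $\mathrm{CH}_0$-trivial, Lemma 2.1 therefore gives data $(a_i,d_i,m_i,\tau_i)$ satisfying (2), (3) and
$$\sum_i\pm\,a_i=1. \tag{4}$$

### Proof of Theorem 3

(a) By hypothesis, each symmetric $k$-endomorphism $a_i$ is an integer $e_i$. The trace formula gives $\tau_i=ge_i$. So (3) becomes
$$e_i\big(\Theta-(g-1)d_iP\big)=0.$$

Fix a prime $\ell$, and denote $\ell$-primary components in the torsion group $H^1(k,J)$ by a subscript. By (4), some $e_i$ is prime to $\ell$. For this $i$,
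$$\Theta_\ell=(g-1)d_iP_\ell.$$

If $P_\ell=0$, this says $\Theta_\ell=0=(g-1)P_\ell$.

If $P_\ell\neq0$, then (2) shows that $d_i$ is prime to $\ell$. Since $2\Theta=0$, it follows that $d_i\Theta_\ell=\Theta_\ell$. Dividing by $d_i$ gives $\Theta_\ell=(g-1)P_\ell$.

(b) By [BW1, §4], we have $g=2$ and $T^1\cong F$. Moreover, the classes of conics form a theta divisor on $T^2$ defined over $k$. By (1),
$$\Theta+2P=0. \tag{5}$$
This holds without any hypothesis on $\mathrm{NS}(J_{\bar k})$.

If $X$ is $\mathrm{CH}_0$-trivial, part (a) gives $\Theta=P$. Then $3P=0$ by (5) and $2P=0$ by (1), so $P=0$. Thus $X$ contains a line, and projection from it is birational onto $\mathbf P^3$. The converse is clear.

(c) Here $g=2$, and $T^2$ is the Hilbert scheme of conics ([HT2, §5], [KP]). If $X$ is stably rational, then $2P=2\Theta=0$, so $X$ contains a conic over $k$. It also has a $k$-point. By [HT2, Theorem 1], a Fano threefold of degree 18 with a point and a conic is rational. ∎

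### Proof of Theorem 1

Write the quintic as $h(t)=t(t^2-1)(t^2-4)-1$. It is negative at $0,\pm1,\pm2$ and positive at $-3/2$, $1/2$ and $3$. So it has two negative and three positive roots.

No real point of $X$ has $x_0=0$. Hence $X$ contains no real line, and
$$X(\mathbf R)=\Big\{x\in S^4:\sum a_ix_i^2=0\Big\}\cong S^1\times S^2.$$

The discriminant of the pencil is $-t\,h(t)$, which has six distinct roots. So $X$ is smooth, and $J_{\mathbf C}$ is the Jacobian of $y^2=t\,h(t)$. This curve is isomorphic to $y^2=u^5h(1/u)$.

Modulo 2, $h=t^5+t^3+1$ is irreducible. Modulo 11, its only roots are $-3$ and $5$, both simple, so it has an irreducible cubic factor. The Galois group of $h$ thus contains a 5-cycle and a 3-cycle, and is $A_5$ or $S_5$.

Zarhin [Z] proved that the Jacobian of $y^2=f(u)$ has geometric endomorphism ring $\mathbf Z$ when $f$ has degree $n\ge5$ and Galois group $A_n$ or $S_n$. So $\mathrm{End}(J_{\mathbf C})=\mathbf Z$, and Theorem 3(b) applies over $\mathbf R$. ∎

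### Proof of (b)⇒(c) in Theorem 2

The condition on $X(\mathbf R)$ was recalled in §1. The group $H^1(\mathbf R,J)$ is killed by 2. So $P$ has order two, and $\Theta=0$ by (5).

Equations (2) and (4) give $P=\sum m_id_iP$. Hence $m_id_i$ is odd for some $i$. For this $i$, equation (2) gives $a_iP=P$, and then (3) gives $P=\tau_iP$. So $\tau_i$ is odd.

As $d_i$ is odd, the torsors $T^{d_i}$ and $F$ are isomorphic over $\mathbf R$. The image of $C_i$ in $F$ is a curve of odd $\theta$-degree. ∎

## 3. Parametrizing points by Hecke modifications

Let $X\subset\mathbf P^5_k$ be a smooth intersection of two quadrics, with a point $o\in X(k)$.

### 3.1. Classical geometry

Let $\Delta\to\mathbf P^1$ be the genus two curve parametrizing the families of planes on the quadrics of the pencil.

The lines through $o$ on these quadrics form a quadric surface bundle $Q\to\mathbf P^1$. It has six singular geometric fibres, each a cone over a smooth conic, and its total space is smooth. Sending $x$ to the line $ox$ gives a birational map $X\dashrightarrow Q$. The lines in the fibres of $Q$ form a smooth conic bundle over $\Delta$. Let $\alpha\in\mathrm{Br}(\Delta)$ be its class.

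**(L)** *If $X$ contains a line over a field $E$, then $\alpha$ vanishes over $E(\Delta)$.*

Indeed, over $E(\Delta)$ the generic form of the pencil has rank six, Witt index at least two and trivial signed discriminant. It is therefore hyperbolic.

The pairs $(x,\Pi)$, where $x\in X$ and $\Pi\ni x$ is a plane on a quadric of the pencil, form a smooth conic bundle $\mathcal P\to X\times\Delta$. We use the following theorem ([N], [NR]; see also [BO, §2]).

> Over $\bar k$, one has $\mathcal P=\mathbf P(\mathcal S)$ for a rank two bundle $\mathcal S$ with $\det\mathcal S=\mathcal O_X(1)\boxtimes\eta$, where $\deg\eta$ is odd. The map $x\mapsto\mathcal S_x$ identifies $X_{\bar k}$ with the moduli space of stable rank two bundles on $\Delta_{\bar k}$ of determinant $\eta$.

Put
$$\mathcal A=\mathcal End(\mathcal S_o),\qquad M=\mathcal Hom(\mathcal S_o,\mathcal S),\qquad N=\det:M\to\mathcal O_X(1)\boxtimes\mathcal O_\Delta.$$

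These objects descend to $k$. Indeed, $\mathcal P$ is defined over $k$, and it determines $\mathcal S$ up to a line bundle from $\Delta$. An isomorphism of such bundles inducing the identity on $\mathcal P$ is unique up to a scalar. Both ambiguities cancel in $\mathcal A$, in $M$ and in $\det\mathcal S\otimes\det\mathcal S_o^{-1}$. So the descent data are canonical and satisfy the cocycle condition.

Thus $\mathcal A$ is a quaternion Azumaya algebra on $\Delta$ of class $\alpha$. The sheaf $M$ is a right $\mathcal A$-module, locally free of rank one, with $M_o=\mathcal A$. We have $N(sb)=N(s)\,\mathrm{Nrd}(b)$, and $N$ takes local generators to local generators.

**(V)** *Pull $M$ back to a discrete valuation ring. If $N(s)$ has odd valuation for a rational section $s$, then $\alpha$ vanishes over the residue field.*

To see this, rescale $s$ to be primitive. Its reduction is then a nonzero isotropic vector for a multiple of the norm form.

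### 3.2. An invariant of points

The following invariant is modelled on that of Colliot-Thélène and Skorobogatov [CS]. For a field $E\supset k$, let $A_E$ be the generic fibre of $\mathcal A$ over $E(\Delta)$. For $x\in X(E)$, choose an $E$-basis of $\mathcal O_X(1)_x$ and a generator $s$ of the generic fibre of $M_x$. Set
$$\rho(x)=N(s)\in E(\Delta)^*/E^*\,\mathrm{Nrd}(A_E^*).$$
This does not depend on the choices, and $\rho(o)=1$.

**Lemma 3.1.** *If $x\in X(E)$ is rationally equivalent to $o$, then $\rho(x)=1$.*

*Proof.* The group of reduced norms is generated by the norms from finite splitting fields [GS, §2.6]. In particular, field norms preserve reduced norms. So $\rho$ extends, by taking norms, to a homomorphism on zero-cycles of $X_E$.

Let $\nu:C\to X_E$ be a morphism from a smooth projective connected curve, and let $h\in E(C)^*$. We must show that $\rho(\nu_*\mathrm{div}\,h)=1$.

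Put $K=E(\Delta)$. Choose a rational section $l$ of $\nu^*\mathcal O(1)$ on $C$ and a rational section $s$ of $\nu^*M$ on $C_K$, both generators along $\mathrm{div}\,h$. Let $r=N(s)/l\in K(C)^*$. By Weil reciprocity, $\rho(\nu_*\mathrm{div}\,h)$ is represented by
$$r(\mathrm{div}\,h)=h(\mathrm{div}\,r)=h(\mathrm{div}\,N(s))\cdot h(\mathrm{div}\,l)^{-1}.$$
The second factor lies in $E^*$. By (V), the first is a product of squares and of norms from splitting fields of $A_E$. So it is a reduced norm. ∎

**Proposition 3.2.** *There are open subsets $U_n$ of affine spaces over $k$ and $k$-morphisms $\psi_n:U_n\to X$ with the following property. If $E\supset k$ is a field and $x\in X(E)$ satisfies $\rho(x)=1$, then $x\in\psi_n(U_n(E))$ for all large $n$.*

*Proof. Construction.* Let $L=\omega_\Delta^{n}$. Choose a power $L'$ of $\omega_\Delta$ such that
$$H^1(\Delta,\mathcal A\otimes L'\otimes L^{-2})=0. \tag{6}$$
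Consider the pairs
$$(s,b)\in H^0(\mathcal A\otimes L)\times H^0(\mathcal A\otimes L')$$
such that $\mathrm{Nrd}(s)\ne0$ and $b$ is invertible along $D=\mathrm{div}\,\mathrm{Nrd}(s)\in|L^2|$. They form an open set. To such a pair attach the right ideal
$$I(s,b)=bs\,(\mathcal A\otimes L^{-1}\otimes L'^{-1})+\mathcal A(-D)\subset\mathcal A.$$
It equals $\mathcal A$ away from $D$. Near $D$ it is generated by $bs$, because $\mathrm{Nrd}(s)=s\bar s$. So these ideals form a family of locally free $\mathcal A$-modules of rank one.

Geometrically, $I(s,b)\otimes L=\mathcal Hom(\mathcal S_o,\mathcal V)$ for a rank two bundle $\mathcal V$ with
$$\det\mathcal V=\eta\otimes L^2(-D)\cong\eta.$$
Let $U_n$ be the open set where $\mathcal V$ is stable, and let $\psi_n$ be the classifying morphism. On geometric points it is characterized by
$$M_{\psi_n(s,b)}\cong I(s,b)\otimes L\quad\text{as }\mathcal A\text{-modules}.$$
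It is therefore Galois-equivariant and defined over $k$.

*Choice of $s$.* Suppose $\rho(x)=1$. Choose a generic generator of $M_x$ whose norm lies in $E^*$. It identifies $M_x$ with a lattice $\mathfrak m\subset A_E$. At each closed point $p$ we have $\mathfrak m_p=c_p\mathcal A_p$, where $\mathrm{Nrd}(c_p)$ is a unit. We may take $c_p=1$ for almost all $p$.

Let $\mathfrak j$ be the lattice with stalks
$$\mathfrak j_p=\{s\in\mathcal A_p: sc_p\in\mathcal A_p\}.$$
Over $\bar E$, the elementary divisor theorem gives
$$c_p=u\,\mathrm{diag}(\pi^e,\pi^{-e})\,u',$$
where $\pi$ is a uniformizer, $e\geq0$, and $u,u'\in\mathcal A_p^*$. The element $s=\mathrm{diag}(1,\pi^e)u^{-1}$ lies in $\mathfrak j_p$, and both $s$ and $sc_p$ are nonzero modulo $\pi$.

Take $n$ so large that $\mathfrak j\otimes L$ is globally generated. A general section $s$ then has $\mathrm{Nrd}(s)\ne0$, and both $s$ and $sc_p$ have nonzero reduction at every $p$. At the finitely many points with $c_p\ne1$, these are nonempty open conditions by the previous paragraph. Elsewhere we use that a general section of a globally generated rank four bundle on a curve vanishes nowhere. Since $E$ is infinite, we can choose $s$ over $E$.

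*Choice of $b$.* Consider the right ideals
$$I_0=s\mathcal A\otimes L^{-1},\qquad I_1=s\mathfrak m\otimes L^{-1}.$$
Each is locally generated by an element with nonzero reduction whose reduced norm defines $D=\mathrm{div}\,\mathrm{Nrd}(s)$. In particular, both contain $\mathcal A(-D)$.

The residue algebras of $\mathcal A$ along $D$ contain nonzero zero divisors. Since $\mathcal O_D$ is Artinian, $\mathcal A|_D\cong \mathrm{Mat}_2(\mathcal O_D)$.

A $2\times2$ matrix over a local ring, with a unit entry and determinant zero, has as image a direct summand of rank one. Hence the image of $I_i$ in $\mathcal A|_D$ is $\mathrm{Hom}(\mathcal O_D^2,\ell_i)$ for a rank one direct summand $\ell_i\subset\mathcal O_D^2$.

Some element of $\mathrm{GL}_2(\mathcal O_D)$ carries $\ell_0$ to $\ell_1$. After trivializing $L'|_D$, we lift it by (6) to a section $b$ of $\mathcal A\otimes L'$ over $E$. Then
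$$I(s,b)=I_1\cong M_x\otimes L^{-1}.$$
So $(s,b)\in U_n(E)$ and $\psi_n(s,b)=x$. ∎

**Corollary 3.3.** *If the generic point $\xi\in X(k(X))$ satisfies $\rho(\xi)=1$, then $X$ is retract rational.*

*Proof.* A lift of $\xi$ to $U_n(k(X))$ is a rational section of $\psi_n$. ∎

### Proof of Theorem 4

$R$-equivalent points are rationally equivalent. Conversely, let $x,o\in X(k)$ be rationally equivalent, and use $o$ as the base point. By Lemma 3.1 and Proposition 3.2, both points lie in $\psi_n(U_n(k))$ for large $n$. The line through two preimages gives a morphism $\mathbf P^1_k\to X$ joining them.

Now suppose that $X$ is $\mathrm{CH}_0$-trivial. It has a zero-cycle of degree one, so the generic quadric of the pencil is isotropic by Springer's theorem. By the Amer–Brumer theorem, $X$ has a $k$-point $o$. The generic point $\xi$ is rationally equivalent to $o$ over $k(X)$. By Lemma 3.1 and Corollary 3.3, $X$ is retract rational. The converse holds for any smooth projective variety. ∎

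## 4. Sufficiency over the reals

We write $H^i(K)$ for $H^i(K,\mathbf Z/2)$. We use the following standard results.

- **Merkurjev–Suslin.** The group $H^3(K)$ is the 2-torsion subgroup of $H^3(K,\mathbf Q/\mathbf Z(2))$. For a quaternion algebra $A$, one has $(r)\cup[A]=0$ if and only if $r\in\mathrm{Nrd}(A^*)$. See [CP, §2.1].
- **Kahn–Rost–Sujatha** [KRS]. For a smooth quadric surface $S$ over $K$, the map $H^3(K,\mathbf Q/\mathbf Z(2))\to H^3_{\rm nr}(K(S)/K,\mathbf Q/\mathbf Z(2))$ is surjective. See also [CP, §2.1].
- **Faddeev** [GS, §6.9]. A class in $H^3(K(t))$ with no residues on $\mathbf P^1_K$ is constant. For any class, the corestrictions of its residues sum to zero.
- **Witt.** A Brauer class on a smooth projective real curve that vanishes at all real points is zero.

**Proposition 4.1.** *Let $Q\to\mathbf P^1_{\mathbf R}$ be a quadric surface bundle with smooth projective total space. Assume that it has singular geometric fibres, all of them cones over smooth conics, and that $Q(\mathbf R)$ is nonempty and connected.*

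*Let $K$ be the function field of a smooth projective geometrically connected real curve $B$. Then every class $\beta\in H^3(K(Q))$ unramified on $Q_K$ comes from $H^3(K)$.*

*Proof.* Let $\Delta\to\mathbf P^1$ be the discriminant double cover. Let $\alpha\in\mathrm{Br}(\Delta)$ be the class of the conic bundle of lines in the fibres.

The set of $t\in\mathbf P^1(\mathbf R)$ with $Q_t(\mathbf R)=\emptyset$ is the complement of a closed connected set. So it is empty, or an open arc whose ends are branch points. Let $\Sigma\subset\Delta(\mathbf R)$ be the set where $\alpha\ne0$. It is the preimage of the closure of that arc. Thus *$\Sigma$ is empty or a single circle*.

*Step 1: descent to the base.* The field $K(t)(\sqrt{-1})$ has cohomological dimension two, so $H^3(K(t),\mathbf Q/\mathbf Z(2))$ is killed by 2. By Kahn–Rost–Sujatha and Merkurjev–Suslin, $\beta$ comes from a class $\beta_0\in H^3(K(t))$.

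*Step 2: residues.* Let $e$ be a closed point of $\mathbf P^1_K$. The fibre $Q_e$ is integral and $\beta$ is unramified. Hence the residue $\partial_e\beta_0\in\mathrm{Br}(\kappa(e))$ dies in the function field of $Q_e$.

If $Q_e$ is smooth with nontrivial discriminant, the Brauer group of $\kappa(e)$ injects into that of this function field. Otherwise $Q_e$ is the square of a conic or a cone over a conic, and the kernel is generated by the class of that conic.

So whenever $\partial_e\beta_0\neq0$, we can choose a point $e'\in\Delta_K$ above $e$ with
$$\kappa(e')=\kappa(e),\qquad \partial_e\beta_0=\alpha(e').$$
Let $Z$ be the sum of the chosen points. Reciprocity gives
$$\sum_{e'\in Z}\mathrm{cores}_{\kappa(e')/K}\,\alpha(e')=0\quad\text{in }\mathrm{Br}(K). \tag{7}$$

*Step 3: moving $Z$.* This step uses approximation as in Bröcker's EPT theorem (see [BW2, §4]). Let $\bar Z$ be the closure of $Z$ in $\Delta\times B$. For general $b\in B(\mathbf R)$, the map $\bar Z\to B$ is étale over $b$. Evaluating (7) at $b$ shows that $\bar Z$ meets $\Sigma\times\{b\}$ in an even number of points.

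Let $B_j$ be a component of $B(\mathbf R)$. The real line bundle defined by $\mathcal O(\bar Z)$ on the torus $\Sigma\times B_j$ is thus trivial along the first factor. If it is nontrivial along the second, add to $\bar Z$ a fibre $\Delta\times\{b_j\}$ with $b_j\in B_j$. We obtain an algebraic line bundle that restricts to $\mathcal O(Z)$ on $\Delta_K$ and has a continuous nowhere vanishing section on $\Sigma\times B(\mathbf R)$.

The real locus of $\Delta\times B$ lies in an affine open set. By Stone–Weierstrass, we can approximate this continuous section by an algebraic section on that open set. The divisor of the resulting rational section avoids $\Sigma\times B(\mathbf R)$.

Restricting to $\Delta_K$, we obtain $f\in K(\Delta)^*$ with
$$\mathrm{div}\,f=Z-Z',$$
where the closure of each point $e'$ of $Z'$ avoids $\Sigma\times B(\mathbf R)$. The pullback of $\alpha$ to the normalization of this closure vanishes at all real points. By Witt's theorem, $\alpha(e')=0$.

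*Step 4: conclusion.* Put
$$\beta_1=\mathrm{cores}_{K(\Delta)/K(t)}\big((f)\cup\alpha\big).$$
Its residue at $e$ is
$$\sum_{e'\mid e}v_{e'}(f)\,\mathrm{cores}_{\kappa(e')/\kappa(e)}\,\alpha(e')=\partial_e\beta_0.$$
So $\beta_0-\beta_1$ comes from $H^3(K)$.

Over $K(Q)\otimes_{K(t)}K(\Delta)$, the generic quadric has a point and trivial discriminant, so $\alpha$ vanishes there. Hence $\beta_1$ dies in $K(Q)$, and $\beta$ comes from $H^3(K)$. ∎

### Proof of (c)⇒(a) in Theorem 2

We may assume that $C$ is integral over $\mathbf R$. Let $\mathcal L\to C$ be the universal line and $H$ the hyperplane class of $X$.

The lines meeting a given line form a theta divisor on $F_{\mathbf C}$ [GH, Ch. 6]. So $\mathcal L$ pushes forward to the class $(C\cdot\theta)H$ on $X$. Since $(C\cdot\theta)$ is odd, the image of $\mathcal L$ is a prime divisor $Y\in|mH|$ with $m$ odd, and $\mathcal L\to Y$ has odd degree.

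Choose $o\in X(\mathbf R)\setminus Y$ and use the notation of §3. Put $K=\mathbf R(\Delta)$, and let $A$ be the generic fibre of $\mathcal A$, a quaternion algebra over $K$.

The threefold $X$ contains a line over $\mathbf R(\mathcal L)$. By (L), $A$ splits over $K(\mathcal L)$. This is an extension of $K(Y)$ of odd degree, so $A$ splits over $K(Y)$.

Let $q\in H^0(X,\mathcal O(m))$ be an equation of $Y$, and let $l$ be a real linear form with $l(o)\neq0$. Let $s$ be a rational section of $M$ on $X_K$, regular at $o$, with $s(o)=1\in A$. Put
$$r=N(s)\,l^{m-1}/q\in K(X)^*.$$
The value $r(o)$ lies in $\mathbf R^*$. Rescaling $q$, we may assume $r(o)=1$.

Suppose $r$ has odd valuation along a prime divisor of $X_K$. Then either that divisor is $Y_K$, or $N(s)$ has odd valuation along it. In both cases $A$ splits over its function field, in the second by (V). So $(r)\cup[A]$ is unramified on $X_K$, and hence on the birational model $Q_K$.

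The number of components of the real locus is a birational invariant of smooth projective varieties, so $Q(\mathbf R)$ is nonempty and connected. By Proposition 4.1 with $B=\Delta$, the class $(r)\cup[A]$ is constant. It vanishes at $o$, so it is zero.

Thus $r$ is a reduced norm over $K(X)=\mathbf R(X)(\Delta)$. Now $r$ represents $\rho(\xi)$, for the basis $q/l^{m-1}$ of $\mathcal O(1)_\xi$. So $\rho(\xi)=1$, and $X$ is retract rational by Corollary 3.3. ∎

Since (a)⇒(b) always holds, the three conditions of Theorem 2 are equivalent.

### Proof of Theorem 5

The standard model $Q\to\mathbf P^1_u$ satisfies the hypotheses of Proposition 4.1 [CP, §§1.3, 3]. Let $B$ be the curve $w^2=v\,p(-v)$. By [CP, Théorème 1.1], the symbol $(u+v,-1,-1)$ is unramified on $Q\times B$, and $Q$ is $\mathrm{CH}_0$-trivial if and only if this symbol vanishes.

By Proposition 4.1, the symbol comes from $\mathbf R(B)$. Evaluating at a real point of $Q$ with $u=1$ identifies it with $(1+v,-1,-1)$. In $\mathbf R(B)$, the element $v=w^2/p(-v)$ is a sum of two squares. So $1+v$ is a sum of three squares, and the symbol is zero. ∎

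## 5. The retract rational locus

We prove the last assertion of Theorem 2. It is local, so we work in a small ball in the space of pairs of forms. Over this ball, the manifolds $F(\mathbf C)$ form a trivial family, compatibly with the action of $G=\mathrm{Gal}(\mathbf C/\mathbf R)$.

### Periods

Let $\Lambda=H_1(F(\mathbf C),\mathbf Z)$, with the symplectic form $\omega$ given by $\theta$. Complex conjugation acts by an involution $\sigma$ with $\omega(\sigma x,\sigma y)=-\omega(x,y)$. Its eigenspaces $V^\pm\subset\Lambda_{\mathbf R}$ are Lagrangian planes.

The complex structure $I$ anticommutes with $\sigma$. It is determined by the form $h(x,y)=\omega(x,Iy)$ on $V^+$, which is positive definite for the appropriate sign of $\omega$.

The map $X\mapsto h$ is a submersion to the cone of positive definite forms. Indeed, the six roots of the discriminant vary freely, and the Torelli map is a local isomorphism in genus two. So the complex period map is a submersion. It commutes with complex conjugation, and hence is a submersion on fixed loci.

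Let $\mathfrak S$ be the lattice of $\omega$-self-adjoint endomorphisms of $\Lambda$ commuting with $\sigma$. The map $\phi\mapsto\lambda_\phi=\omega(\phi\,\cdot,\cdot)$ identifies $\mathfrak S$ with $H^2(F(\mathbf C),\mathbf Z(1))^G$. Restriction $\phi\mapsto\phi^+$ identifies $\mathfrak S_{\mathbf R}$ with $\mathrm{End}(V^+)$. Under these identifications:

- $(\lambda_\phi\cdot\theta)=\frac12\mathrm{tr}\,\phi=\mathrm{tr}\,\phi^+$;
- $\lambda_\phi$ has type $(1,1)$ if and only if $\phi$ commutes with $I$, that is, if and only if $\phi^+$ is $h$-self-adjoint.

### Measure zero

If (c) holds, there is $\phi\in\mathfrak S$ such that $\phi^+$ is $h$-self-adjoint and has odd trace. Such a $\phi^+$ is not scalar, so self-adjointness is a nontrivial linear condition on $h$. The locus where (c) holds is therefore contained in a countable union of hypersurfaces.

### Density

We first find $\phi_0\in\mathfrak S$ such that $\mathrm{tr}\,\phi_0^+=1$ and $\lambda_{\phi_0}$ lifts to the equivariant cohomology group $H^2_G(F(\mathbf C),\mathbf Z(1))$.

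Choose a symplectic basis $e_1,e_2,f_1,f_2$ of $\Lambda$ such that $e_1,e_2$ span $\Lambda^\sigma$. Then
$$\sigma f_j=-f_j+\sum_i S_{ij}e_i$$
for a symmetric integer matrix $S$.

For a suitable origin, complex conjugation on $F(\mathbf C)=\Lambda_{\mathbf R}/\Lambda$ is $x\mapsto\sigma x+e/2$ with $e\in\Lambda^\sigma$. Changing the origin lets us alter $e$ by any element of $(1+\sigma)\Lambda$. Since $F(\mathbf R)=\emptyset$, the class of $e$ in
$$\Lambda^\sigma/(1+\sigma)\Lambda=\mathrm{coker}(S\bmod2)$$
is nonzero. So $S\bmod2$ has rank at most one.

After changing the basis and the origin, we may assume that $e=e_1$ and $S\equiv\mathrm{diag}(0,\epsilon)\pmod 2$, with $\epsilon\in\{0,1\}$. Adding a symmetric integral combination of the $e_i$ to the $f_j$, we may assume that $S=\mathrm{diag}(0,\epsilon)$.

Now $F(\mathbf C)=T_1\times T_2$ equivariantly, where $T_i$ is the real torus spanned by $e_i,f_i$. The involution reverses the orientation of $T_2$ and fixes its origin. So the invariant submanifold $T_1\times\{0\}$ has a class in $H^2_G(F(\mathbf C),\mathbf Z(1))$. Its ordinary class is $\pm\lambda_{\phi_0}$, where $\phi_0$ is the projector onto $\langle e_2,f_2\rangle$. This $\phi_0$ has the required properties.

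Every $\phi\in\phi_0+2\mathfrak S$ has $\mathrm{tr}\,\phi^+$ odd. Its class $\lambda_\phi$ also lifts to equivariant cohomology, because twice an invariant class lifts by transfer.

The real Lefschetz $(1,1)$ theorem (Krasnov; see [BW2, Proposition 2.8]) says that a class in $H^2_G(F(\mathbf C),\mathbf Z(1))$ whose ordinary class has type $(1,1)$ comes from a real divisor. So if $\phi^+$ is $h$-self-adjoint for some $\phi\in\phi_0+2\mathfrak S$, then $F$ carries a real divisor of odd $\theta$-degree. One of its components then satisfies (c).

Finally, let $h_0$ be any period in our ball. Choose an $h_0$-self-adjoint endomorphism of $V^+$ with distinct eigenvalues. The coset $\phi_0+2\mathfrak S$ has dense image in $\mathbf P(\mathfrak S_{\mathbf R})$. So this endomorphism can be approximated arbitrarily well by real multiples of elements $\phi^+$ from the coset.

Such a $\phi^+$ has two real eigenlines that are nearly $h_0$-orthogonal. They are exactly orthogonal for some $h$ close to $h_0$, and then $\phi^+$ is $h$-self-adjoint. Since the period map is open, the locus where (c) holds is dense. This completes the proof of Theorem 2. ∎
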